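\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}

\title{K\"ahler--Einstein Metrics from an Upper Bound on the\\
Holomorphic Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete K\"ahler manifold whose holomorphic sectional
curvature is bounded above by a negative constant carries a complete
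K\"ahler--Einstein metric of negative scalar curvature. This removes the lower
curvature bound from a theorem of Wu and Yau, with no hypothesis at infinity in
its place. We also prove that any upper bound on the holomorphic sectional
curvature of a complete K\"ahler metric suffices to start a complete
K\"ahler--Ricci flow.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A K\"ahler metric $h$ on a complex manifold $M$ of complex dimension $n$ is
K\"ahler--Einstein with negative scalar curvature if, after scaling,
\begin{equation}\label{KE}
\Ric(h)=-h .
\end{equation}
Complete solutions of \eqref{KE} play the role in higher dimensions that the
hyperbolic metric plays on a Riemann surface. We identify K\"ahler metrics with
their K\"ahler forms, and $M$ is always connected.

Yau conjectured that a compact K\"ahler manifold $(M,\om)$ with negative
holomorphic sectional curvature $H_\om$ admits a solution of \eqref{KE}. This was
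proved by Wu and Yau \cite{WY1} for projective manifolds, and by Tosatti and Yang
\cite{TY} in general. In the noncompact case Wu and Yau obtained the following,
which Tong \cite{Tong} reproved using the K\"ahler--Ricci flow.

\begin{theorem}[Wu--Yau \cite{WY2}]\label{WuYau}
Let $(M,\om)$ be a complete K\"ahler manifold with $-k'\le H_\om\le-k$ for
constants $k'\ge k>0$. Then $M$ admits a unique complete solution of \eqref{KE},
and this solution is uniformly equivalent to $\om$.
\end{theorem}

The two curvature bounds have different roles. The upper bound feeds the Schwarz
lemma. The lower bound makes the whole curvature tensor bounded, so that Shi's
flow \cite{Shi} and the bounded geometry theory of Cheng and Yau \cite{CY} become
available. A closed complex submanifold of $M$ inherits completeness and the upper
bound, but in general not the lower bound. One is led to ask whether the upper
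bound is enough for existence.

The closest earlier result that we know is due to Huang, Lee, Tam and Tong
\cite{HLTT}; see also \cite{HLT}. They allow unbounded curvature, provided that
$M$ has an exhaustion function whose gradient and complex Hessian satisfy a growth
restriction. An upper curvature bound does not supply such a function. For
instance, an exhaustion $\rho\ge1$ with $\Delta\rho\le C\rho$ forces stochastic
completeness, which fails on Cartan--Hadamard manifolds whose curvature tends to
$-\infty$ fast enough. The classical existence theorems \cite{CY,MY} on domains
likewise use an exhaustion, which there comes from pseudoconvexity.

Our first main result answers the question, and even lets the upper bound decay.

\begin{theorem}[\textbf{K\"ahler--Einstein metrics without a lower curvature bound}]
\label{mainKE}
Let $(M,\om)$ be a complete noncompact K\"ahler manifold of dimension $n$.
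\begin{enumerate}
\item[(i)] If $H_\om\le-k$ for some $k>0$, then $M$ admits a unique complete
K\"ahler metric $h$ with $\Ric(h)=-h$. It satisfies $h\ge\frac{(n+1)k}{2n}\om$.
\item[(ii)] There is a constant $\mathcal A=\mathcal A(n)>0$ such that existence
and uniqueness remain true if only $H_\om\le-\mathcal A\varrho^{-2}$, where
$\varrho=r_0+d_\om(o,\cdot)$ for some $o\in M$ and $r_0>0$. In this case
$h\ge\varrho^{-2}\om$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) applies to every complete K\"ahler manifold with sectional curvature at
most $-1$, and to all of its closed complex submanifolds. The uniform equivalence
in Theorem \ref{WuYau} cannot be retained: the metric
$(1-|z|^2)^{-4}i\,dz\wedge d\bar z$ on the disc does not have a negative upper
curvature bound, while those that do may be much smaller than the Poincar\'e
metric near a sequence of points. Thus the comparison in Theorem \ref{mainKE} is
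one-sided.
\end{remark}

The same difficulty arises for the K\"ahler--Ricci flow. Shi's existence theorem
needs bounded curvature. In complex dimension one no curvature hypothesis is
needed \cite{GT}, and Topping \cite[Section 4]{Top} singles out the K\"ahler case
as the natural setting for extending that theory. Under an upper bound on $H_\om$,
existence was proved in \cite{HLTT} in the presence of an exhaustion function as
above. Our second main result removes this assumption too.

\begin{theorem}[\textbf{K\"ahler--Ricci flow without a lower curvature bound}]
\label{mainflow}
Let $(M,\om)$ be a complete noncompact K\"ahler manifold of dimension $n$ with
$H_\om\le\kappa$ for some $\kappa\ge0$. Then there is a smooth family of K\"ahler
metrics on $M\times[0,\frac1{n\kappa})$ with
\[
\frac{\partial g}{\partial t}=-\Ric(g),\qquad g(0)=\om,\qquad
g(t)\ge\Big(\frac1n-\kappa t\Big)\om .
\]
In particular the flow is complete, and it exists for all time if $\kappa=0$.
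\end{theorem}

Both theorems will come from solving the equation
\begin{equation}\label{cont}
g+t\,\Ric(g)=\om
\end{equation}
of Rubinstein \cite{Rub} and La Nave and Tian \cite{LT}, which is a rescaled form
of the equation used in \cite{WY1}. The guiding idea is taken from McLeod's
pseudolocality theorem on large hyperbolic balls \cite{McL}. He first obtains a
crude estimate over a time step of definite length, and then recovers the original
hypothesis, with the original constants, by retreating a definite distance from
the boundary. After rescaling the step can be repeated, and the time reached grows
geometrically.

We do this for approximate solutions of \eqref{cont} satisfying
$\tr_g\om\le\Lambda$. Passing from $t$ to $(1+\eta)t$ first gives the crude bound
$\tr_g\om\le4n\Lambda$, and the constant $\Lambda$ is recovered after a retreat of
order $\sqrt t$. On a compact set the iteration can be started at a very small
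time, over which we have no control. As in the local Ricci flow constructions of
Hochard \cite{Hoc} and Simon and Topping \cite{ST}, the retreats form a geometric
series, so the starting time drops out of the result.

Two new ingredients are needed for a single step, since neither the curvature of
$g$ nor the Levi form of a boundary is controlled. The first, Lemma \ref{pin}, is
a penalised obstacle problem that pins the new metric to the old one in a collar.
The penalisation is concave, and so it is compatible with the Schwarz lemma. To
use it we need cut-off functions whose complex Hessian is bounded below by a
universal multiple of the old metric. These are the second ingredient, and Lemma
\ref{cutoff} constructs them by a further iteration over scales.

We have not determined the best constant in Theorem \ref{mainKE}(ii). Since any
positive constant is enough for Kobayashi hyperbolicity \cite{GW}, we expect the
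following.

\begin{conjecture}[\textbf{Arbitrary quadratic decay}]
A complete K\"ahler manifold with $H_\om\le-a\varrho^{-2}$ for some $a>0$ admits a
complete solution of \eqref{KE}.
\end{conjecture}

Section \ref{prelim} records the known results that we use. Section \ref{lemmata}
contains the three lemmata that make up one step of the iteration. In Section
\ref{final} we run the iteration to prove Theorem \ref{overarching}, and deduce
Theorems \ref{mainKE} and \ref{mainflow} from it.

\section{Preliminary Material}\label{prelim}

From now on $(M,\om)$ is a complete noncompact K\"ahler manifold. For a compact
set $A\subset M$ we write
\[
A[r]:=\{x\in M: d_\om(x,A)\le r\},
\]
which is again compact. The phrase \emph{near $A$} means on an open neighbourhood
of $A$. We use $\Ric(g)=-\ddb\log\det g$ and $\Delta_gu=\tr_g\ddb u$, and we
normalise $H$ so that $H_\om\equiv\kappa$ gives
$\Ric(\om)=\frac{n+1}2\kappa\om$. Any two K\"ahler metrics satisfy
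\begin{equation}\label{amgm}
\tr_gg'-n\ \ge\ n\Big(\big(g'^n/g^n\big)^{1/n}-1\Big)\ \ge\ \log\frac{g'^n}{g^n}.
\end{equation}

The curvature hypothesis enters only through the Chern--Lu formula combined with
Royden's lemma.

\begin{lemma}[Schwarz inequality; \cite{Yau,Roy}]\label{schwarz}
Let $g$ be a K\"ahler metric and $\tau=\tr_g\om$. At a point where
$H_\om\le\kappa\in\R$, take a $g$-unitary frame in which
$\om=\operatorname{diag}(a_1,\dots,a_n)$. Then
\begin{equation}\label{CL}
\Delta_g\log\tau\ge\frac1\tau\sum_ja_j\Ric(g)_{j\bar j}
-\frac{\kappa}{2\tau}\Big(\tau^2+\sum_ja_j^2\Big).
\end{equation}
In particular, if $\Ric(g)\ge\alpha\om-\beta g$ at this point with
$\alpha\ge\kappa/2$, then
\begin{equation}\label{CL2}
\Delta_g\log\tau\ge\Big(\alpha-\frac{n+1}2\kappa\Big)\frac\tau n-\beta .
\end{equation}
\end{lemma}

Suppose that $\Ric(g)\ge-3g$ on a relatively compact ball centred at $x$, and let
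$d=d_g(x,\cdot)$. Laplacian comparison gives $\Delta_gd\le C(n)(1+1/d)$, and hence
\begin{equation}\label{ell}
\Delta_g\ell\le C_1=C_1(n),\qquad\text{where}\quad\ell:=\sqrt{1+d^2}-1 .
\end{equation}
These inequalities hold in both the barrier and the distributional sense, so the
cut locus causes no difficulty below.

\begin{lemma}[Estimates from a lower Ricci bound]\label{local}
There are $C,R_*\ge1$ and $\ep_*>0$, depending only on $n$, with the following
properties. Let $g$ be a K\"ahler metric with $\Ric(g)\ge-3g$ on a relatively
compact ball $\B_g(x,10R)$, and let $u,w$ be smooth there.
\begin{enumerate}
\item[(i)] If $\Delta_gu\ge ae^u-b$ on $\B_g(x,R)$ for constants $a,b>0$, then
$ae^{u(x)}\le b+C(R^{-1}+R^{-2})$.
\item[(ii)] Let $R=R_*$, $u\le1$ and $0\le w\le1$. If $\Delta_gu\ge u-w$ wherever
$u>0$, and the average of $w$ over $\B_g(x,R_*)$ is at most $\ep_*$, then
$u(x)\le\frac1{300}$.
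\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
For (i), put $\zeta=1-d^2/R^2$. At a maximum of $u+2\log\zeta$ we have
\[
ae^u-b\le-2\Delta_g\log\zeta\le C(R^{-1}+R^{-2})\zeta^{-2}.
\]
Multiplying by $\zeta^2$ gives the assertion.

For (ii), put $q=\frac1{600}(1+\ell/C_1)$, so that $\Delta_gq\le q$. Choose $R_*$
so that $q>1$ when $d\ge R_*-1$. Then $U=(u-q)_+$ has compact support in
$\B_g(x,R_*)$ and satisfies $-\Delta_gU+U\le w$ weakly. On this ball the
volume-normalised Sobolev inequality holds with dimension parameter $\nu=2n+2$ and
a constant depending only on $n$ \cite{SC}. Moser iteration therefore bounds
$\sup U$ by $C(n)$ times the normalised $L^\nu$ norm of $w$, and so by
$C(n)\ep_*^{1/\nu}$. Choose $\ep_*$ to make this at most $\frac1{600}$.
\end{proof}

By scaling and letting $R\to\infty$ in (i), we recover the familiar principle that
on a complete manifold with Ricci curvature bounded below,
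\begin{equation}\label{global}
\Delta_gu\ge ae^u-b\quad\Longrightarrow\quad ae^u\le b .
\end{equation}

Next we quote two results on fully nonlinear equations, in the forms that we need.
The first requires no convexity of the boundary.

\begin{theorem}[Dirichlet problem; special case of Theorem 1.1 in \cite{GL}]
\label{dirichlet}
Let $\Omega\subset\subset M$ be open with smooth boundary, and let $g_0$ be a
K\"ahler metric near $\overline\Omega$. Let
$\Phi\in C^\infty(\overline\Omega\times\R)$ be strictly increasing in its second
variable, with $\Phi(\cdot,0)\le0$. Then there is
$\psi\in C^\infty(\overline\Omega)$ with $\psi\ge0$, $\psi|_{\partial\Omega}=0$,
$g_0+\ddb\psi>0$ and $(g_0+\ddb\psi)^n=e^{\Phi(\cdot,\psi)}g_0^n$.
\end{theorem}

Here the zero function is the subsolution required in \cite{GL}.

\begin{theorem}[Small solutions; special case of Theorem 1.1 in \cite{Sav}]
\label{savin}
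Let $F(P,u,z)$ be a continuous function of a symmetric matrix $P$, of $u\in\R$,
and of $z$ in the unit ball of $\R^m$. Suppose that $F$ is nondecreasing in $P$,
that $F(0,0,z)=0$, and that on $\{|P|,|u|\le\ep\}$ it is uniformly elliptic and
bounded in $C^2$. Then there is $c>0$, depending only on $m$, $\ep$ and these
bounds, such that every $C^2$ solution of $F(D^2u,u,z)=0$ with $|u|\le c$
satisfies $|D^2u(0)|\le\ep$.
\end{theorem}

Finally we explain how limits will be taken. Upper bounds come from the complex
hyperbolic metric. On a relatively compact coordinate ball $\{|z|<1\}$ let
$p=-(n+1)\log(1-|z|^2)$. Then $\ddb p$ dominates a multiple of $\om$, and
$(\ddb p)^n$ is comparable to $e^p\om^n$. Consequently, if $0<t\le C$,
$\Theta\le C\om$ and $\Theta+\ddb u>0$, then
\begin{equation}\label{barrier}
\log\frac{(\Theta+\ddb u)^n}{\om^n}\le p+C'\qquad
\text{at any maximum point of }u-tp,
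\end{equation}
where $C'$ is independent of $u$ and $t$.

\begin{lemma}[Compactness]\label{compact}
Let $\Theta_j\to\Theta$ be closed real $(1,1)$-forms converging locally smoothly,
and let $u_j$ be smooth functions on open sets exhausting $M$. Suppose that
$g_j:=\Theta_j+\ddb u_j\ge c\,\om$ for a positive continuous function $c$, and
that $\log(g_j^n/\om^n)-u_j\to0$ locally uniformly. Then a subsequence converges
locally uniformly to a smooth function $u$, and $g:=\Theta+\ddb u$ satisfies
$g\ge c\,\om$ and $g^n=e^u\om^n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{compact}]
The functions $u_j$ are locally bounded below since $g_j\ge c\,\om$, and locally
bounded above by \eqref{barrier}. Hence $g_j^n/\om^n$ is locally bounded, and so
is $g_j$. A subsequence of $u_j$ therefore converges in
$C^{1,\alpha}_{\rm loc}$. The limit has locally bounded Laplacian and solves the
equation in the sense of Bedford and Taylor \cite{BT}. By \cite{YW}, a
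plurisubharmonic function with bounded Laplacian and positive H\"older continuous
Monge--Amp\`ere density lies in $C^{2,\alpha'}_{\rm loc}$ for some $\alpha'>0$.
Schauder theory then gives smoothness.
\end{proof}

\section{Positivity Preservation Lemmata}\label{lemmata}

In this section we assume that $H_\om\le\kappa$ with $\kappa\ge0$, and we put
\[
K:=\frac{n+1}2\kappa .
\]
Our first lemma solves a Monge--Amp\`ere equation on the region where a source
term $\sigma$ is positive, while keeping a universal lower bound on the metric.

\begin{lemma}[Pinned solutions]\label{pin}
Given $\Lambda\ge1$ and $b\in(0,1)$ there is $L=L(n,\Lambda,b)$ with the following
property. Let $A$ be compact and $\lambda\in\{1,2\}$. Suppose that K\"ahler
metrics $\gamma,g_0$ and a smooth function $\sigma$, defined near $A[2L]$, satisfy
\begin{enumerate}
\item[(i)] $\Ric(\gamma)\ge-3\gamma$ and $\gamma\ge\om/\Lambda$;
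\item[(ii)] $(1-\frac b{4n})\gamma\le g_0\le(1+\frac b{4n})\gamma$;
\item[(iii)] $\sigma\le1$ everywhere, and $\sigma\le-b$ outside $A$;
\item[(iv)] $\Ric(g_0)+\lambda g_0+\ddb\sigma\ge(K+\frac1\Lambda)\om$.
\end{enumerate}
Then there is a smooth function $\psi$ near $A[L]$ such that $g:=g_0+\ddb\psi>0$
and
\begin{enumerate}
\item[(a)] $\tr_g\om\le4n\Lambda$ on $A[L]$;
\item[(b)] $0\le\lambda\psi\le\sup\sigma_++b/8$, and $\psi\le b$ near
$\partial A[L]$;
\item[(c)] $\log(g^n/g_0^n)=\lambda\psi-\sigma$ on $\{\sigma\ge b\}$.
\end{enumerate}
\end{lemma}

We impose the obstacle $\psi\ge0$ through a penalty parameter $N$. The
nondegeneracy argument for the classical obstacle problem \cite{Caf} shows that, in
the limit $N\to\infty$, the solution sticks to the obstacle at a definite distance
from $A$. There $g$ is close to $g_0$, and this provides a boundary condition for
the Schwarz inequality. The size of $N$ may depend on all the data, because it
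does not appear in the conclusions.

\begin{proof}[Proof of Lemma \ref{pin}]
Fix a smooth convex $f:\R\to\R$ with $f(s)=s_+$ for $|s|\ge b/8$, and put
$\mu(X,Y)=X-f(X-Y)$. Then $0\le f'\le1$ and
\[
\min\{X,Y\}-b/8\le\mu(X,Y)\le\min\{X,Y\},
\]
with equality on the right if $|X-Y|\ge b/8$. Choose an open set $\Omega$ with
smooth boundary such that $A[2L]\subset\Omega\subset\subset M$ and the hypotheses
hold near $\overline\Omega$. For $N\ge2$, Theorem \ref{dirichlet} gives
$\psi\ge0$, vanishing on $\partial\Omega$, with
\begin{equation}\label{penal}
\log\frac{g^n}{g_0^n}=\mu(X,Y),\qquad X:=\lambda\psi-\sigma,\quad Y:=N\psi .
\end{equation}
At a positive maximum of $\psi$ we have $\mu\le0$, and so $\min\{X,Y\}\le b/8$.
This proves the first part of (b). In particular $\lambda\psi\le2$.

Choose $R$ with $b(R-1)>16C_1$, and set $L:=R\sqrt\Lambda+2$. Consider the shell
\[
\Sigma:=\{L-1\le d_\om(\cdot,A)\le L+1\}.
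\]

\smallskip\noindent\underline{Claim 1:} We have $N\psi\le b/2$ on $\Sigma$.

\noindent\underline{Proof of Claim 1:}
At a point outside $A$ where $N\psi>b/2$ we have $X\ge b$, and so $\mu\ge3b/8$. At
such a point \eqref{amgm} and (ii) give
\begin{equation}\label{nondeg}
\Delta_\gamma\psi\ge\mu-\Big(\tr_\gamma g_0-n-\log\frac{g_0^n}{\gamma^n}\Big)
\ge\frac{3b}8-n\Big(\frac b{4n}\Big)^2\ge\frac b4 .
\end{equation}
Suppose that $N\psi(x)>b/2$ for some $x\in\Sigma$. By (i), the closed ball
$\overline\B_\gamma(x,R)$ is a compact subset of $A[2L]\setminus A$. Let $\ell$ be
the function in \eqref{ell} for this ball. By the choice of $R$, the function
$\psi-b\ell/(8C_1)$ is negative on the boundary. It therefore has an interior
maximum, at which $\psi\ge\psi(x)$ and $\Delta_\gamma\psi\le b/8$. This
contradicts \eqref{nondeg}.\hfill$\dagger$

\smallskip
Claim 1 completes the proof of (b). It also gives $X-Y\ge b/2$ on $\Sigma$, so
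that
\begin{equation}\label{stiff}
\log(g^n/g_0^n)=N\psi\qquad\text{on }\Sigma .
\end{equation}

\noindent\underline{Claim 2:} If $N$ is large, then $g\ge g_0/2$ on
$\partial A[L]$.

\noindent\underline{Proof of Claim 2:}
By \eqref{amgm} and \eqref{stiff} we have $\Delta_{g_0}Y\ge NY$ on $\Sigma$. Fix a
smooth $\xi\ge0$ that equals $1$ near $\partial\Sigma$ and vanishes on
$\Sigma':=\{|d_\om(\cdot,A)-L|\le\frac12\}$. A positive maximum of $Y-\xi$ over
$\Sigma$ is interior, and there $NY\le\Delta_{g_0}\xi$. Hence $Y\to0$ uniformly on
$\Sigma'$ as $N\to\infty$.

Cover $\partial A[L]$ by finitely many holomorphic charts. For $x\in\partial A[L]$
put $u(z)=Y(x+z/\sqrt N)$, and let $Q(z)$ be the matrix of $g_0$ at
$x+z/\sqrt N$. On the unit ball, \eqref{stiff} becomes
\[
{\det}_+\big(Q^{-1}(Q+u_{j\bar k})\big)-e^u=0,
\]
where $\det_+$ is the product of the positive parts of the eigenvalues. For every
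small $\ep>0$ this equation satisfies the hypotheses of Theorem \ref{savin},
uniformly in $x$ and in large $N$. Thus
$\psi_{j\bar k}(x)=u_{j\bar k}(0)\to0$ uniformly in $x$.\hfill$\dagger$

\smallskip
We now prove (a). Since $f$ is convex, $\ddb\mu\le(1-f')\ddb X+f'\ddb Y$.
Therefore \eqref{penal} gives
\[
\Ric(g)\ge(1-f')\big(\Ric(g_0)+\lambda g_0+\ddb\sigma-\lambda g\big)
+f'\big(\Ric(g_0)+Ng_0-Ng\big).
\]
As $g_0\ge\om/(2\Lambda)$, for large $N$ we have
$\Ric(g_0)+Ng_0\ge(K+\frac N{4\Lambda})\om$ on $A[L]$. Together with (iv), this
yields
\[
\Ric(g)\ge\Big(K+\frac\beta{4\Lambda}\Big)\om-\beta g,\qquad
\beta:=(1-f')\lambda+f'N>0 .
\]
By \eqref{CL2}, the function $\tau=\tr_g\om$ satisfies
$\Delta_g\log\tau\ge\beta(\frac\tau{4n\Lambda}-1)$. Hence $\tau\le4n\Lambda$ at an
interior maximum. The same bound holds on $\partial A[L]$ by Claim 2, and (a)
follows.

For (c), fix a smooth $\chi:M\to[0,1]$ that is supported in $\{\sigma>b/2\}$ and
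equals $1$ on $\{\sigma\ge b\}$. Let $s>0$ be small. A negative minimum of
$\psi-s\chi$ can only occur where $\chi>0$ and $\psi<s$. At such a point
\[
n\log(1-Cs)\le\log(g^n/g_0^n)\le X\le2s-b/2,
\]
with $C$ independent of $N$ and $s$. This is impossible for some small $s$
independent of $N$. So $\psi\ge s$ on $\{\sigma\ge b\}$. For large $N$ we then
have $Y\ge X+b/8$ on this set, which means that $\mu=X$.
\end{proof}

To apply Lemma \ref{pin} we need source terms that satisfy both (iii) and (iv).
They are provided by the next result.

\begin{lemma}[Cut-off functions]\label{cutoff}
Given $\Lambda\ge1$ there are $L,B\ge1$, depending only on $n$ and $\Lambda$, with
the following property. Suppose that $K\le1$, that $A$ is compact, and that
$\gamma$ is a K\"ahler metric near $A[L]$ with $\Ric(\gamma)\ge-3\gamma$ and
$\gamma\ge\om/\Lambda$. Then there is a smooth $\chi:M\to[0,1]$, supported in
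$A[L]$, with
\[
\chi\ge0.99\ \text{ on }A\qquad\text{and}\qquad\ddb\chi\ge-B\gamma .
\]
\end{lemma}

Cut-off functions exist at very small scales, and we will double the scale
repeatedly without changing $L$ or $B$. To do so we first build a function $v$
that has the right Hessian bound, but is known to be large on $A$ only in an
averaged sense. We then use $v$ as a source in Lemma \ref{pin}. The resulting
metric has a lower Ricci bound, which converts the averaged information into
pointwise information. The cut-off function from the previous scale is only used
to keep the solution away from the obstacle. It enters with a small coefficient,
and this is why the constant $B$ does not deteriorate.

\begin{proof}[Proof of Lemma \ref{cutoff}]
After replacing $\om$ by $12\om$ and $\gamma$ by $12\Lambda\gamma$, we may assume
that
\begin{equation}\label{normal}
\gamma\ge\om,\qquad\Ric(\gamma)\ge-\tfrac14\gamma,\qquad K\le\tfrac18 .
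\end{equation}
These conditions persist if both metrics are multiplied by $r^{-2}\ge1$. Let
$\de=\de(n)\in(0,\frac14)$ be a small constant, to be fixed below, and put
\[
B=\frac1\de,\qquad b=\frac\de{1000},\qquad D=60\sqrt n\,R_*,\qquad
L=2(D+1+2L_1),
\]
where $L_1=L(n,8,b)$ is the constant from Lemma \ref{pin}. For $r\in(0,1]$
consider the statement
\begin{quote}
$(\mathcal C_r)$: for every compact $E$ with $E[Lr]\subset A[L]$ there is a smooth
$\chi:M\to[0,1]$, supported in $E[Lr]$, with $\chi\ge0.99$ on $E$ and
$\ddb\chi\ge-Br^{-2}\gamma$.
\end{quote}
If $r$ is small in terms of the geometry of $\om$ near $A[L]$, then mollifying the
indicator function of $E[r/2]$ at scale $r/4$ gives a cut-off function with
$|\ddb\chi|_\om\le C(n)r^{-2}$. We require $1/\de\ge C(n)$, so that
$(\mathcal C_r)$ holds for all small $r$. The lemma follows from $(\mathcal C_1)$,
so it suffices to show that $(\mathcal C_{r/2})$ implies $(\mathcal C_r)$. Fix
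$E$, and rescale so that $r=1$.

Choose a smooth $\rho:M\to[0,4\de]$ that equals $4\de$ on $E[D]$ and is supported
in $E[D+1]$. On a smoothly bounded neighbourhood of $E[L]$, use Theorem
\ref{dirichlet} to solve
\[
\gamma_v^n=e^{m(v-\rho)}\gamma^n,\qquad\gamma_v:=\gamma+\ddb v>0,
\]
with zero boundary values. The maximum principle gives $0\le v\le4\de$ and
$v\le\rho+C/m$, with $C$ independent of $m$. Fix $m\ge\de^{-2}$ so large that
$v\le\rho+4b$.

By $(\mathcal C_{1/2})$ there is a cut-off function $\chi_0$, supported in
$E':=E[D+1+L/2]$, with $\chi_0\ge0.99$ on $E[D+1]$ and
$\ddb\chi_0\ge-4B\gamma$. Note that $E'[2L_1]\subset E[L]$. Put
\[
\sigma:=\tfrac14v+b(4\chi_0-2).
\]
Then $\sigma\le\de+2b$ everywhere, $\sigma\le-b$ outside $E'$, and
$\sigma\ge\frac14v+b$ on $E[D+1]$. Moreover $\ddb\sigma\ge-\frac12\gamma$, so
\eqref{normal} gives
\begin{equation}\label{ricsource}
\Ric(\gamma)+\gamma+\ddb\sigma\ge\tfrac14\gamma\ge(K+\tfrac18)\om .
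\end{equation}
Apply Lemma \ref{pin} to the set $E'$, with $g_0=\gamma$, $\lambda=1$ and
$\Lambda=8$. We obtain $g=\gamma+\ddb\psi\ge\om/(32n)$ on $E'[L_1]$, where
$0\le\psi\le\de+3b$. By (c) and \eqref{ricsource},
\begin{equation}\label{plateau}
\log(g^n/\gamma^n)=\psi-\sigma\le1\qquad\text{and}\qquad\Ric(g)\ge-g
\qquad\text{on }E[D].
\end{equation}
Fix $x\in E$ and write $\B_j=\B_g(x,jR_*)$. By the choice of $D$, the closure of
$\B_{10}$ is a compact subset of $E[D]$. Put $w:=4\de-v\in[0,4\de]$.

\smallskip\noindent\underline{Claim:} The $g$-average of $w$ over $\B_1$ is at
most $C(n)\de^2$.

\noindent\underline{Proof of Claim:}
We begin with a form of the Chern--Levine--Nirenberg inequality \cite{CLN} that
needs only Lipschitz cut-off functions. Let
\[
G:=g+\gamma+\gamma_v=3g+\ddb u,\qquad u:=v-2\psi,\qquad|u|\le1 .
\]
If $S$ is a closed positive $(n-1,n-1)$-form and $\xi$ is Lipschitz with compact
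support, then integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\int\xi^2e^u\,\ddb u\wedge S
&=-\int\xi^2e^u\,i\partial u\wedge\bar\partial u\wedge S
-2\operatorname{Re}\int\xi e^u\,i\partial\xi\wedge\bar\partial u\wedge S\\
&\le\int e^u\,i\partial\xi\wedge\bar\partial\xi\wedge S .
\end{align*}
Let $\zeta$ take values in $[0,1]$, be $1$-Lipschitz for $g$, equal $1$ on $\B_2$,
and vanish outside $\B_3$. Taking $\xi=\zeta^k$ and $S=G^{k-1}\wedge g^{n-k}$, we
find that
\[
\int_{\B_3}\zeta^{2k}G^k\wedge g^{n-k}
\le C(n)\int_{\B_3}\zeta^{2k-2}G^{k-1}\wedge g^{n-k+1}\qquad(1\le k\le n).
\]
Combining these inequalities with the Bishop--Gromov theorem gives
\begin{equation}\label{mass}
\int_{\B_2}G^n\le C(n)\Vol_g\B_1 .
\end{equation}

Now let $S=\sum_{j=0}^{n-1}\gamma_v^j\wedge\gamma^{n-1-j}$, so that
$g\wedge S\le nG^n$. On $E[D]$ we have
\[
\ddb w\wedge S=\gamma^n-\gamma_v^n=(1-e^{-mw})\gamma^n .
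\]
Let $\xi$ be $1$-Lipschitz for $g$, equal to $1$ on $\B_1$, and zero outside
$\B_2$. Integrating by parts as before,
\[
\int\xi^2w(1-e^{-mw})\gamma^n=\int\xi^2w\,\ddb w\wedge S
\le\int w^2\,i\partial\xi\wedge\bar\partial\xi\wedge S
\le C(n)\de^2\int_{\B_2}G^n .
\]
Also $we^{-mw}\le1/m\le\de^2$, while $\gamma^n\le G^n$ and $g^n\le e\gamma^n$. The
claim now follows from \eqref{mass}.\hfill$\dagger$

\smallskip
The constant in the claim does not depend on $\de$. We may therefore fix
$\de=\de(n)$ so small that the average of $w/(4\de)$ is at most $\ep_*$. On $E[D]$
we have $\sigma\ge\de-w/4$, and $\Delta_g\psi=n-\tr_g\gamma\le\psi-\sigma$ by
\eqref{amgm} and \eqref{plateau}. Hence
\[
\Delta_g\Big(1-\frac\psi\de\Big)\ge\Big(1-\frac\psi\de\Big)-\frac w{4\de}.
\]
Lemma \ref{local}(ii) shows that $\psi(x)/\de\ge1-\frac1{300}$, and this holds for
every $x\in E$.

Finally take a smooth convex function $F$ with $F(s)=0$ for $s\le\frac1{300}$ and
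$F(s)=s-\frac2{300}$ for $s\ge\frac3{300}$. Put $\chi=F(\psi/\de)$ on $E'[L_1]$.
By Lemma \ref{pin}(b), $\chi$ vanishes near the boundary of this set, so it
extends smoothly by zero. We have $0\le\chi\le1$, and $\chi\ge0.99$ on $E$. Since
$0\le F'\le1$ and $\ddb\psi\ge-\gamma$, we also have
$\ddb\chi\ge-\gamma/\de=-B\gamma$. This proves $(\mathcal C_r)$.
\end{proof}

We can now formulate the hypothesis that will reproduce itself. Fix $T>0$ with
$KT<1$ and a smooth closed $(1,1)$-form $\theta\ge0$ on $M$. Put
\[
\Lambda:=\frac{3n}{1-KT}.
\]
For $t\in(0,T]$ and $\de>0$, we call a smooth function $\vph$ on an open set a
\emph{$(t,\de)$-solution} if the form $g:=\om+t(\theta-\Ric(\om))+\ddb\vph$ is
positive and satisfies
\begin{equation}\label{ABC}
(\mathbf A)\ \ \tr_g\om\le\Lambda,\qquad
(\mathbf B)\ \ \Ric(g)\ge-\frac2tg,\qquad
(\mathbf C)\ \ \Big|\log\frac{g^n}{\om^n}-\frac\vph t\Big|\le\de .
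\end{equation}
This notion is unchanged if $\om$, $\vph$, $t$ and $T$ are multiplied by the same
positive constant.

\begin{lemma}[One step without loss]\label{step}
There is $\de_0=\de_0(n,\Lambda)>0$ such that for each $\de\in(0,\de_0]$ there are
$\eta,J>0$, depending only on $n$, $\Lambda$ and $\de$, with the following
property. Let $A$ be compact, and let $0<t\le t'\le\min\{(1+\eta)t,T\}$. If there
is a $(t,\de)$-solution near $A[J\sqrt{t'}]$, then there is a
$(t',\frac34\de)$-solution near $A$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
Rescale so that $t'=1$. Then $K\le1-3n/\Lambda$. Let $L_1$ and $B$ be the
constants from Lemma \ref{cutoff}, and let $L_2=L(n,\Lambda,\de)$ be the constant
from Lemma \ref{pin}. Choose $R=R(n)\ge R_*$ so that the term $C(R^{-1}+R^{-2})$
in Lemma \ref{local}(i) is at most $1$. Put
\[
\de_0=\frac1{12B},\qquad\eta=\frac\de{200n\Lambda},\qquad
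D=1+21R\sqrt{n\Lambda},\qquad J=D+L_1+2L_2 .
\]

Let $\vph$ be the given $(t,\de)$-solution and let $\gamma$ be its metric. Then
$\Ric(\gamma)\ge-3\gamma$ and $\gamma\ge\om/\Lambda$. As a first approximation at
time $1$ we take $\vph_0:=\vph/t$, whose associated form is
\[
g_0:=\om+\theta-\Ric(\om)+\ddb\vph_0=\frac1t\gamma-\Big(\frac1t-1\Big)\om .
\]
By $(\mathbf A)$ we have $(1-\Lambda\eta)\gamma\le g_0\le(1+\eta)\gamma$. By
$(\mathbf C)$, the function $f:=\log(g_0^n/\om^n)-\vph_0$ therefore satisfies
$|f|\le\de+2n\Lambda\eta=1.01\de$. The definition of $f$ also gives
\begin{equation}\label{ricf}
\Ric(g_0)+g_0+\ddb f=\om+\theta .
\end{equation}

Let $\chi$ be the cut-off function given by Lemma \ref{cutoff} for the set $A[D]$.
It is supported in $A':=A[D+L_1]$. Put
\[
\sigma:=f+3\de(2\chi-1).
\]
Then $\sigma\le4.01\de$ everywhere, $\sigma\le-\de$ outside $A'$, and
$\sigma\ge1.9\de$ on $A[D]$. Since $6\de\,\ddb\chi\ge-\frac12\gamma\ge-g_0$,
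equation \eqref{ricf} gives
\begin{equation}\label{ricsigma}
\Ric(g_0)+2g_0+\ddb\sigma\ge\om .
\end{equation}
So Lemma \ref{pin} applies to the set $A'$ with $\lambda=2$ and $b=\de$. It
produces $g=g_0+\ddb\psi$ with the crude bound $\tr_g\om\le4n\Lambda$, and with
\[
0\le\psi\le\tfrac12\big(4.01+\tfrac18\big)\de\le2.1\de .
\]
By (c) and \eqref{ricsigma}, on $A[D]$ we have
\begin{equation}\label{neweq}
\log(g^n/g_0^n)=2\psi-\sigma\qquad\text{and}\qquad\Ric(g)\ge\om-2g .
\end{equation}
We will show that $\vph':=\vph_0+\psi-1.5\de$, whose metric is $g$, satisfies
\eqref{ABC} on $A[1]$ with parameters $(1,\frac34\de)$. Property $(\mathbf B)$ is
contained in \eqref{neweq}.

Let $x\in A[1]$. The crude bound shows that the closure of $\B_g(x,10R)$ is a
compact subset of $A[D]$. By \eqref{CL2} and \eqref{neweq}, the function
$\tau=\tr_g\om$ satisfies $\Delta_g\log\tau\ge3\tau/\Lambda-2$ on this ball. Lemma
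\ref{local}(i) gives $3\tau(x)/\Lambda\le3$. Thus $(\mathbf A)$ holds with its
original constant.

On the same ball, \eqref{amgm} and \eqref{neweq} give
$\Delta_g\psi\le2\psi-\sigma\le2\psi-1.9\de$. Hence $u:=0.95-\psi/\de$ satisfies
$u\le1$ and $\Delta_gu\ge2u$. Lemma \ref{local}(ii), with $w=0$, gives
$\psi(x)\ge0.9\de$. Therefore $|\psi-1.5\de|\le0.6\de$ on $A[1]$, and there
\[
\Big|\log\frac{g^n}{\om^n}-\vph'\Big|
=\big|\psi-1.5\de+6\de(1-\chi)\big|\le0.6\de+0.06\de\le\tfrac34\de .
\]
This is $(\mathbf C)$.
\end{proof}

\section{Existence for a Definite Time}\label{final}

Both main results will be deduced from the following theorem.

\begin{theorem}\label{overarching}
Let $(M,\om)$ be a complete noncompact K\"ahler manifold with $H_\om\le\kappa$,
where $\kappa\ge0$, and put $K=\frac{n+1}2\kappa$. Let $\theta\ge0$ be a smooth
closed $(1,1)$-form, and let $T>0$ satisfy $KT<1$. Then there is a complete
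K\"ahler metric $g$ on $M$ with
\[
g+T\,\Ric(g)=\om+T\theta\qquad\text{and}\qquad\tr_g\om\le\frac n{1-KT}.
\]
\end{theorem}

The proof uses Lemma \ref{step} in two ways. First we hold $\de$ fixed and let the
time grow geometrically up to $T$. Then we hold the time fixed and drive $\de$ to
zero.

\begin{proof}[Proof of Theorem \ref{overarching}]
Let $\eta$ and $J$ be the constants from Lemma \ref{step} for $\de=\de_0$, and put
\[
t_j:=(1+\eta)^{-j}T,\qquad r_j:=J\sum_{i=0}^{j-1}\sqrt{t_i},\qquad
r_\infty:=\lim_{j\to\infty}r_j<\infty .
\]
Let $A$ be compact. As $t\downarrow0$, the forms $\om+t(\theta-\Ric(\om))$
converge smoothly to $\om$ on the compact set $A[r_\infty+1]$. Since $\Lambda>n$,
the zero function is a $(t_j,\de_0)$-solution near $A[r_j]$ for all large $j$.

By Lemma \ref{step}, a $(t_{j+1},\de_0)$-solution near $A[r_{j+1}]$ yields a
$(t_j,\de_0)$-solution near $A[r_j]$. After finitely many steps we reach a
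$(T,\de_0)$-solution near $A$.

So $(T,\de_0)$-solutions exist near every compact set. Applying Lemma \ref{step}
with $t=t'=T$, we see by induction that $(T,(\frac34)^j\de_0)$-solutions exist
near every compact set, for every $j$. Choose such solutions $\vph_j$ on open sets
exhausting $M$. Apply Lemma \ref{compact} with $u_j=\vph_j/T$ and
$\Theta_j=\om/T+\theta-\Ric(\om)$. This gives a smooth function $\vph$ on $M$ with
\[
g:=\om+T(\theta-\Ric(\om))+\ddb\vph\ge\om/\Lambda\qquad\text{and}\qquad
g^n=e^{\vph/T}\om^n .
\]
The metric $g$ is complete and satisfies $g+T\Ric(g)=\om+T\theta$. In particular
$\Ric(g)\ge(\om-g)/T$, so the bound on $\tr_g\om$ follows from \eqref{CL2} and
\eqref{global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainKE}]
In both cases $H_\om\le0$. So Theorem \ref{overarching} applies with $\kappa=0$,
$\theta=0$ and any $T>0$. Dividing the resulting metric by $T$ gives a complete
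metric $h_T$ with
\[
\Ric(h_T)=\om/T-h_T\ge-h_T\qquad\text{and}\qquad\tau:=\tr_{h_T}\om\le nT .
\]
We need a bound on $\tau$ that is independent of $T$.

In case (i), \eqref{CL2} gives $\Delta_{h_T}\log\tau\ge\frac{(n+1)k}{2n}\tau-1$.
Hence $\tau\le\frac{2n}{(n+1)k}$ by \eqref{global}.

In case (ii), let $Q:=\sup\tau\varrho^{-2}$, which is finite, and suppose that
$Q>1$. Choose $x$ with $\tau(x)\ge\frac12Q\varrho(x)^2$. Since
$\om\le Q\varrho^2h_T$, the function $\log\varrho$ is $\sqrt Q$-Lipschitz for
$h_T$. So $\varrho\le e\varrho(x)$ on $\B_{h_T}(x,Q^{-1/2})$, and on this ball
\eqref{CL2} gives
\[
\Delta_{h_T}\log\tau\ge\frac{\mathcal A\,\tau}{2e^2\varrho(x)^2}-1 .
\]
Lemma \ref{local}(i) yields $\mathcal AQ/(4e^2)\le1+2CQ\le(1+2C)Q$. This is a
contradiction if we fix $\mathcal A>4e^2(1+2C)$. Hence $\tau\le\varrho^2$.

Now $u_T:=\log(h_T^n/\om^n)$ satisfies $h_T=\om/T-\Ric(\om)+\ddb u_T$. Letting
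$T\to\infty$ and applying Lemma \ref{compact}, we obtain a K\"ahler metric
$h=-\Ric(\om)+\ddb u$ with $h^n=e^u\om^n$. Thus $\Ric(h)=-h$. The metric $h$ obeys
the asserted lower bound, and in either case this bound implies completeness.

Uniqueness follows from the usual argument \cite{Yau}. If $h'$ is another complete
solution and $u=\log(h'^n/h^n)$, then $h'=h+\ddb u$. By \eqref{amgm} we have
$\Delta_h(u/n)\ge e^{u/n}-1$, so $u\le0$ by \eqref{global}. Exchanging $h$ and
$h'$ gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainflow}]
We use the implicit Euler scheme, also known as the Ricci iteration \cite{Rub}.
Fix $T<\frac1{n\kappa}$ and a step size $s>0$ with $Ks<\frac1n-\kappa T$. Put
$t_k=ks$ and $c_k=\frac1n-\kappa t_k$. For $t_k\le T$ we construct K\"ahler
metrics with $g_0=\om$ and
\begin{equation}\label{euler}
g_{k+1}+s\,\Ric(g_{k+1})=g_k,\qquad\tr_{g_k}\om\le1/c_k .
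\end{equation}
Given $g_k$, apply Theorem \ref{overarching} to the metric $c_k\om$, with time $s$
and $\theta=(g_k-c_k\om)/s\ge0$. This gives a complete metric $g_{k+1}$ that
solves the equation in \eqref{euler}, and so has Ricci curvature bounded below.

To verify the trace bound, let $\tau=\tr_{g_{k+1}}\om$, and let $b_j$ be the
diagonal entries of $g_k$ in the frame of Lemma \ref{schwarz}. Then
$\sum a_j/b_j\le\tr_{g_k}\om\le1/c_k$. The Cauchy--Schwarz inequality gives
$\sum a_jb_j\ge c_k\tau^2$, and so \eqref{CL} implies
\[
\Delta_{g_{k+1}}\log\tau\ge\frac{c_k\tau-1}s-\kappa\tau=\frac{c_{k+1}\tau-1}s .
\]
By \eqref{global} we have $\tau\le1/c_{k+1}$, which completes the construction.

Next we bound $g_k$ from above, locally in space and uniformly in $s$. Put
$v_k=\log(g_k^n/\om^n)$ and $\vph_k=s\sum_{j=1}^kv_j$, so that
$g_k=\om-t_k\Ric(\om)+\ddb\vph_k$. On a coordinate ball, \eqref{barrier} gives
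$v_k\le p+C'$ at a maximum point of $\vph_k-t_kp$. By induction on $k$,
\begin{equation}\label{phibound}
\vph_k\le t_k(p+C').
\end{equation}
For $k\ge1$ let $w_k:=v_{k+1}-\vph_k/t_k$, and let $w_0:=0$. Direct computation
gives
\[
v_{k+1}-v_k=w_k-\big(1-\tfrac1k\big)w_{k-1}\qquad\text{and}\qquad
s\,\ddb w_k=g_{k+1}-\big(1+\tfrac1k\big)g_k+\tfrac1k\om .
\]
Suppose that $w_{k-1}\le n$. Then \eqref{amgm} shows that $y:=w_k/n-(1-\frac1k)$
satisfies $s\Delta_{g_k}y\ge e^y-(1+\frac1k)$. By \eqref{global} we have
$y\le\frac1k$, that is, $w_k\le n$. So $v_{k+1}\le n+\vph_k/t_k$ for all $k\ge1$,
while $v_1=\vph_1/t_1$. In view of \eqref{euler} and \eqref{phibound}, on each
compact set
\begin{equation}\label{twosided}
C^{-1}\om\le g_k\le C\om\qquad\text{and}\qquad|\vph_k-\vph_{k-1}|\le Cs,
\end{equation}
with $C$ independent of $s$ and $k$.

Interpolate the functions $\vph_k$ linearly in time. By \eqref{twosided} and a
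diagonal argument in $T$, they converge locally uniformly on
$M\times[0,\frac1{n\kappa})$ along a sequence $s\to0$. Call the limit $\vph$. It
remains to prove that $\vph$ is smooth and that
$g(t):=\om-t\Ric(\om)+\ddb\vph(t)$ solves the flow.

In a chart where $\om=\ddb u_0$, put $u_k=u_0+t_k\log\det\om+\vph_k$, and let $u$
be the corresponding limit. Then $g_k=\ddb u_k$ and $(u_k-u_{k-1})/s=F(D^2u_k)$,
where
\[
F(D^2u):=\min\big\{\log\det Q+\tr\big(Q^{-1}(u_{j\bar l})\big)-n\ :\
Q=Q^*,\ C^{-1}I\le Q\le CI\big\}
\]
and $C$ is large. The operator $F$ is concave and uniformly elliptic, and it
equals $\log\det(u_{j\bar l})$ when $C^{-1}I\le(u_{j\bar l})\le CI$. Comparing
$u_k$ with a test function at a discrete maximum or minimum shows that $u$ is a
viscosity solution of $\partial_tu=F(D^2u)$ for $t>0$.

To include $t=0$, extend $u$ to small negative times by a smooth function whose
Taylor series at $t=0$ is the formal solution with initial value $u_0$. The
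extension is a viscosity solution of $\partial_tu-F(D^2u)=E$, where $E$ is smooth
and vanishes for $t\ge0$. Viscosity solutions of concave uniformly parabolic
equations with H\"older right-hand side lie locally in the parabolic class
$C^{2,\alpha}$ \cite{LW}. By \eqref{twosided}, the complex Hessian of $u$ stays in
the range where $F=\log\det$, so Schauder theory shows that $u$ is smooth.

Applying $\ddb$ to the equation $\partial_tu=\log\det(u_{j\bar l})$ gives
$\partial_tg=-\Ric(g)$, and $g(0)=\om$. The lower bound
$g(t)\ge(\frac1n-\kappa t)\om$ is inherited from \eqref{euler}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{Caf} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).
\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).
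\bibitem{CLN} S. S. Chern, H. Levine and L. Nirenberg, \emph{Intrinsic norms on a complex manifold}, in Global Analysis, Univ. Tokyo Press, 1969.
\bibitem{GT} G. Giesen and P. M. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations 36 (2011).
\bibitem{GW} R. E. Greene and H. Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. 699, Springer, 1979.
\bibitem{GL} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010).
\bibitem{Hoc} R. Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.
\bibitem{HLT} S. Huang, M.-C. Lee and L.-F. Tam, \emph{Instantaneously complete Chern--Ricci flow and K\"ahler--Einstein metrics}, Calc. Var. Partial Differential Equations 58 (2019).
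\bibitem{HLTT} S. Huang, M.-C. Lee, L.-F. Tam and F. Tong, \emph{Longtime existence of K\"ahler--Ricci flow and holomorphic sectional curvature}, Comm. Anal. Geom. 30 (2022).
\bibitem{LT} G. La Nave and G. Tian, \emph{A continuity method to construct canonical metrics}, Math. Ann. 365 (2016).
\bibitem{McL} A. D. McLeod, \emph{Improved pseudolocality on large hyperbolic balls}, arXiv:1807.09005.
\bibitem{MY} N. Mok and S.-T. Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. 39 (1983).
\bibitem{Roy} H. L. Royden, \emph{The Ahlfors--Schwarz lemma in several complex variables}, Comment. Math. Helv. 55 (1980).
\bibitem{Rub} Y. A. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).
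\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{Shi} W.-X. Shi, \emph{Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. 45 (1997).
\bibitem{ST} M. Simon and P. M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).
\bibitem{Tong} F. Tong, \emph{The K\"ahler--Ricci flow on manifolds with negative holomorphic curvature}, arXiv preprint, 2018.
\bibitem{Top} P. M. Topping, \emph{Ricci flows with unbounded curvature}, Proceedings of the ICM, Seoul 2014; arXiv:1408.6866.
\bibitem{TY} V. Tosatti and X. Yang, \emph{An extension of a theorem of Wu--Yau}, J. Differential Geom. 107 (2017).
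\bibitem{LW} L. Wang, \emph{On the regularity theory of fully nonlinear parabolic equations II}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{YW} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012).
\bibitem{WY1} D. Wu and S.-T. Yau, \emph{Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016).
\bibitem{WY2} D. Wu and S.-T. Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. 33 (2020).
\bibitem{Yau} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).
\end{thebibliography}

\end{document}
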